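# Sharp spreading estimates at all times for quantum walks and the Fibonacci Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** For one-dimensional quantum walks and Schrödinger operators whose generalized eigenfunctions satisfy a doubling condition, we determine every position moment up to constant factors. The estimate holds at every time, without time averaging. All Fibonacci walks and Fibonacci Hamiltonians satisfy the condition, and their $p$-th moment is comparable to $\int\nu([E-\frac1t,E+\frac1t])^{-p}\,d\mu(E)$, where $\nu$ is the density of states and $\mu$ is the spectral measure. We deduce anomalous transport for all pairs of distinct rotation coins off one explicit curve, and we prove Piéchon's formula for the phase-averaged exponents.

## 1. Introduction

### 1.1 Setting

We treat two models on $\ell^2(\mathbb Z,\mathbb C^2)$.

**Quantum walks.** Take coins $C_n=(q_n^{ij})\in U(2)$ with $\inf_n|q_n^{22}|>0$. In the coordinates $\psi(n)=(\psi^\uparrow(n),\psi^\downarrow(n-1))$, the walk is
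$$\binom{(U\psi)_1(n+1)}{(U\psi)_2(n)}=C_n\binom{\psi_1(n)}{\psi_2(n+1)}.$$
We write $U=e^{-iH}$. Energies and their distances are taken modulo $2\pi$, and times are integers. The equation $Uu=e^{-iz}u$ reads $u(n+1)=T_n(z)u(n)$, where
$$T_n(z)=\frac1{q_n^{22}}\begin{pmatrix}e^{iz}\det C_n&q_n^{12}\\-q_n^{21}&e^{-iz}\end{pmatrix}.$$

**Schrödinger operators.** Let $(Hu)_j=u_{j+1}+u_{j-1}+V_ju_j$ with $V$ real and bounded. We group sites as $u(n)=(u_{2n},u_{2n-1})$ and let $T_n(z)$ be the two-step transfer matrix.

In both models, $T(n,m;z)$ is the transfer matrix from $m$ to $n$, $T(n;z)=T(n,0;z)$, and $\Sigma$ is the spectrum. Fix $\psi=\delta_0v$ with $v\in\mathbb C^2$ a unit vector. Let $\mu$ be its spectral measure, and put
$$\psi_t=e^{-itH}\psi,\qquad X_p(t)=\sum_n(1+|n|)^p|\psi_t(n)|^2,\qquad P(N,t)=\sum_{|n|>N}|\psi_t(n)|^2 .$$
The exponents $\beta^\pm(p)$ are the upper and lower limits of $\log X_p(t)/(p\log t)$. Their time-averaged versions are $\tilde\beta^\pm(p)$, and $\alpha^\pm=\lim_{p\to\infty}\beta^\pm(p)$. We write $B(E,r)=[E-r,E+r]$.

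**Fibonacci models.** Let $\Omega$ be the subshift of the substitution $S:a\mapsto ab,\ b\mapsto a$, and let $\varphi$ be the golden ratio. For $\omega\in\Omega$, a Fibonacci walk has $C_n=C_{\omega_n}$ for two fixed coins. The Fibonacci Hamiltonian has $V_j=\lambda\mathbf 1_{\{\omega_j=a\}}$ with $\lambda>0$. The spectrum does not depend on $\omega$, and $\nu$ denotes the density of states.

Let $I(E)$ be the Fricke–Vogt invariant, recalled in §6. For the Hamiltonian, $I=\lambda^2/4$. If the coins are rotations by $\theta_a,\theta_b\in(-\frac\pi2,\frac\pi2)$, then [DFO, Lemma 7.3] gives
$$I(E)=\kappa^2\sin^2E,\qquad \kappa=\sec\theta_a\sec\theta_b\,|\sin\theta_a-\sin\theta_b| .$$

### 1.2 Previous results

The main theorem of Damanik, Fillman and Ong [DFO, Theorem 7.1] concerns rotation coins with $\theta_b>\pi/4$ and $\theta_a$ close to $\pi/2$. It states that
$$\frac1{1+\tau}-\frac{3\tau+\eta}{p(1+\tau)}\le\tilde\beta^-(p)\le\beta^+(p)\le\frac{2\log\varphi}{\log(c\kappa)},\tag{1}$$
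where $\tau\sim6\log\kappa/\log\varphi$ and $\eta\sim\log\kappa/\log\varphi$. The lower bound comes from their general Theorem 2.1. Damanik, Munger and Yessen [DMY] proved positive time-averaged lower bounds for all angles.

More is known for the Fibonacci Hamiltonian. There are time-averaged lower bounds [DKL, KKL, DT1] and upper bounds at large coupling [DT2, DT3]. Damanik, Gorodetski and Yessen [DGY] identified $\lim_{p\to\infty}\tilde\beta^\pm(p)$ for every $\lambda$. Without time averaging, Leclerc [L] obtained power decay of the phase-averaged return amplitude, in particular at weak coupling.

Piéchon [P] predicted that the exponent of order $p$, averaged over the starting site, is the generalized dimension $D_\nu(1-p)$; see also Mantica [M]. One-sided inequalities of this kind were proved for Julia matrices [BS] and Harper-type operators [BGS]. The latter paper notes that its method does not apply to the Fibonacci model.

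For Fibonacci models, I know of no earlier matching upper and lower bounds at any finite $p$. Nor do I know of a power-law lower bound for a fixed $\omega$ that holds at all times.

### 1.3 New results

For a finite integer interval $J$, put
$$Q_J(z)=\sum_{n\in J}T(n;z)^*T(n;z),\qquad D_J(z)=\sqrt{\det Q_J(z)} .$$
For $J=[-N,N]$ we write $Q_N$ and $D_N$. Define
$$L(E,t)=\min\{N\ge1:\ D_N(E)\ge t\}.$$
This is a two-sided version of the length scale of Killip, Kiselev and Last [KKL], which builds on [JL]. Our hypothesis strengthens the growth conditions used in [DKL, DT1]:

> **(D)** There is $C_D$ such that $Q_J(E)\le C_D\,Q_{J'}(E)$ for all $E\in\Sigma$ and all adjacent intervals $J,J'$ of equal length.

**Theorem A.** Assume (D). For every $p>0$ and every $t\ge1$,
$$X_p(t)\asymp\int L(E,t)^p\,d\mu(E).$$
The constants depend only on $p$, $C_D$, and $\inf|q_n^{22}|$ or $\|V\|_\infty$. Moreover, $\beta^\pm(p)=\tilde\beta^\pm(p)\ge c>0$ for all $p>0$.

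**Theorem B.** Every Fibonacci walk and every Fibonacci Hamiltonian satisfies (D). For each $p>0$, uniformly in $\omega$, $v$ and $t\ge1$,
$$X_p(t)\asymp\int\nu\big(B(E,1/t)\big)^{-p}\,d\mu(E).$$
Let $\overline X_p$ be the average of $X_p$ over $\omega$ and over $v\in\{e_1,e_2\}$. Then
$$\overline X_p(t)\asymp\int\nu\big(B(E,1/t)\big)^{-p}\,d\nu(E),$$
so the phase-averaged exponents equal $D_\nu^\pm(1-p)$. In particular, $\overline X_1(t)$ is comparable to the number of intervals of length $1/t$ needed to cover $\Sigma$.

**Theorem C.** In a Fibonacci model, let $I_-$ and $I_+$ be the minimum and maximum of $I$ on $\Sigma$. The following hold for all $\omega$, $v$ and $p>0$.

1. If $I_->0$, then
$$\frac{\log\varphi}{\log3+\frac23\log(2+\sqrt{I_+})}\le\beta^-(p)\le\beta^+(p)\le\alpha^+<1 .$$
This covers the Hamiltonian at every coupling. If $I_->5$, then also $\alpha^+\le4\log\varphi/\log(I_-/5)$.

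2. For rotation coins with $\theta_a\ne\theta_b$, we have $I_->0$ unless
$$\varphi\operatorname{artanh}(\sin\theta_a)+\operatorname{artanh}(\sin\theta_b)=0.$$
On this curve, $\alpha^\pm=1$.

3. Fix $\theta_b\in(0,\frac\pi2)$. As $\theta_a\uparrow\frac\pi2$, uniformly in $p$,
$$\Big(\frac32-o(1)\Big)\frac{\log\varphi}{\log\kappa}\le\beta^\pm(p)\le\alpha^\pm=(2+o(1))\frac{\log\varphi}{\log\kappa}.$$

For comparison, the lower bound in (1) is time-averaged. It is vacuous for $p$ below roughly $19\log\kappa/\log\varphi$, and it never exceeds $(\frac16+o(1))\log\varphi/\log\kappa$. Part 3 gains a factor of nine, holds for every $p$, and needs no averaging. It also shows that the upper bound in (1) is asymptotically attained as $p\to\infty$. We do not claim that $\beta^+(p)=\beta^-(p)$.

We also improve [DFO, Theorem 2.1] under its own hypotheses, without (D). That theorem has $3\gamma$ where the next one has $2\gamma$.

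**Theorem D.** Consider any walk, with $v=e_1$. Let $\gamma\ge0$, let $K$ be large, and put $R=K^{1/(1+\gamma)}$. Suppose $\|T(n,m;E)\|\le CR^\gamma$ for $|n|,|m|\le R$ and all $E$ in a set $\mathcal A$ of real energies. If $\mathcal B$ is the $1/K$-neighborhood of $\mathcal A$, then
$$\frac2K\sum_{t\ge0}e^{-2t/K}P(R/2,t)\gtrsim|\mathcal B|\,K^{-2\gamma/(1+\gamma)} .$$

**CMV matrices.** Theorems A and D also apply to extended CMV matrices with $\sup|\alpha_n|<1$. Take $C_{n-1}=\begin{pmatrix}\rho_n&-\alpha_n\\\bar\alpha_n&\rho_n\end{pmatrix}$ with $\rho_n=\sqrt{1-|\alpha_n|^2}$. The CMV matrix is the restriction of $U^2$ to the span of the vectors $\delta_{2m}e_1$ and $\delta_{2m+1}e_2$. Up to an index shift, its Szegő matrices at $e^{-2iE}$ have the same norms as $T(n,m;E)$. Time-averaged lower bounds transfer because $P(N+1,2k+1)\le P(N,2k)$.

## 2. Preliminaries

Write $A[\xi]=\xi^*A\xi$. Inequalities between Hermitian matrices are inequalities of forms, and $\|\cdot\|_J$ is the $\ell^2$ norm on $J$.

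Let $G(z)$ be $(U-e^{-iz})^{-1}$ for walks and $(H-z)^{-1}$ otherwise. For $0<|\operatorname{Im}z|\le1$, the spectral theorem gives
$$\|G(z)g\|^2\asymp\int|x-z|^{-2}\,d\mu_g(x).\tag{2}$$

Put $\sigma=\operatorname{diag}(1,-1)$ for walks and $\sigma=\begin{pmatrix}0&-i\\i&0\end{pmatrix}$ otherwise. In both cases $\det T_n$ is a constant of modulus one, and $T_n(\bar z)^*\sigma T_n(z)=\sigma$. The adjugate is linear on $2\times2$ matrices, so
$$\sigma Q_J(\bar z)\sigma=\operatorname{adj}Q_J(z)=D_J(z)^2Q_J(z)^{-1},\qquad 2D_J(z)^2=\sum_{n,m\in J}\|T(n,m;z)\|_{HS}^2 .\tag{3}$$
Thus $D_J\ge|J|$, and $D_J$ does not depend on the choice of origin. For bounded $z$, adding a point to $J$ changes $D_J$ by a bounded factor.

For finitely supported $g$, define the entire function
$$\hat g(z)=\sum_nT(n;\bar z)^*g(n).$$

**Jump formula.** Let $g$ be supported in $J$, and let a sequence $w$ solve $(U-e^{-iz})w=g$, respectively $(H-z)w=g$. Then $w=T(\cdot\,;z)\xi_-$ to the left of $J$ and $w=T(\cdot\,;z)\xi_+$ to the right of $J$, where
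$$\xi_+-\xi_-=c(z)\,\sigma\hat g(z).\tag{4}$$
Here $c(z)=-e^{iz}$ for walks and $c(z)=i$ otherwise. Every $\xi_-$ occurs, since the equation can be solved recursively.

To check (4), let $u$ be a homogeneous solution at $\bar z$ and put $W(n)=u(n)^*\sigma w(n)$. For walks, unitarity of $C_n$ gives
$$W(n+1)-W(n)=-e^{iz}\big(\overline{u_1(n+1)}\,g_1(n+1)+\overline{u_2(n)}\,g_2(n)\big).$$
In the Schrödinger case the difference is $i(\bar u_{2n}g_{2n}+\bar u_{2n+1}g_{2n+1})$. Now sum over $n$.

**Eigenfunction expansion.** Let $M$ be the $2\times2$ spectral measure of the pair $\delta_0e_1,\delta_0e_2$, so that $\mu=M[v]$. The map $g\mapsto\hat g$ extends to an isometry into $L^2(M)$, with
$$d\mu_g=\hat g^*\,dM\,\hat g,\qquad \hat\psi_t(x)=e^{-itx}v .\tag{5}$$
This standard fact follows from (4). Indeed, $h=g-\sum_i\hat g_i(H)\delta_0e_i$ is finitely supported and has $\hat h\equiv0$. By (4), all the vectors $G(z)h$ are supported in one finite interval. There are no finitely supported eigenvectors, so $h=0$.

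The next lemma is a variant of the perturbation estimate in [JL, KKL].

**Lemma 1.** Let $E$ lie in a fixed bounded real set, and suppose $|z-E|D_J(E)\le A$. If solutions $u$ at $E$ and $w$ at $z$ agree at a point of $J$, then $\|w\|_J\asymp_A\|u\|_J$. Hence $D_J(z)\asymp_AD_J(E)$, and $Q_J(z)\asymp_AQ_J(E)$ if $0\in J$.

*Proof.* Let $n_0$ be the common point. Variation of constants gives
$$|w(n)-u(n)|\le C|z-E|\sum_m\|T(n,m;E)\|\,|w(m)|,$$
where $m$ runs from $n_0$ towards $n$, excluding $n$. By Cauchy–Schwarz and (3),
$$|w(n)-u(n)|^2\le a_n\sum_m|w(m)|^2,\qquad \sum_{n\in J}a_n\lesssim_A1.$$
Summing gives $\|u\|_J\lesssim_A\|w\|_J$. The discrete Gronwall inequality, applied on each side of $n_0$, gives $\|w\|_J^2\lesssim e^{2\sum a_n}\|u\|_J^2$. ∎

Applying the lemma to a minimal subinterval on which $D(E)\ge1/r$, we obtain
$$|z-E|\le r\le1\ \text{ and }\ D_J(E)\ge1/r\quad\Longrightarrow\quad D_J(z)\gtrsim1/r.\tag{6}$$

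**Proof of Theorem D.** Let $x\in\mathcal B$ and $z=x+i/K$. Choose $E\in\mathcal A$ with $|z-E|\le2/K$. By (3), $D_R(E)\lesssim K$, so Lemma 1 gives $Q_R(z)\asymp Q_R(E)$. Variation of constants and Gronwall's inequality also give, for $|n|,|m|\le R$,
$$\|T(n,m;z)\|\lesssim R^\gamma e^{C'R^{1+\gamma}/K}\lesssim R^\gamma.$$
Hence $Q_R(z)\lesssim R^{2\gamma}Q_{J_\pm}(z)$ for $J_\pm=\pm(R/2,R]$.

Apply (4) to $w=G(z)\psi$, so that $\xi_+-\xi_-=c(z)e_1$. Put
$$s=\|w\|_{J_+}^2+\|w\|_{J_-}^2=\sum_\pm Q_{J_\pm}(z)[\xi_\pm].$$
By (3), the two diagonal entries of $Q_R(E)$ are equal. Therefore
$$s\gtrsim R^{-2\gamma}Q_R(E)[e_1]=\tfrac12R^{-2\gamma}\operatorname{tr}Q_R(E).$$
On the other hand, $\max|\xi_\pm|\gtrsim1$, and the least eigenvalue of $Q_{J_\pm}$ is at least $D_{J_\pm}^2/\operatorname{tr}Q_{J_\pm}$. This gives $s\gtrsim R^2/\operatorname{tr}Q_R(E)$.

Multiplying the two bounds yields $s\gtrsim R^{1-\gamma}$. By Parseval's identity, the time average in the theorem is at least a constant times
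$$K^{-1}\int_{\mathcal B}s\,dx\gtrsim|\mathcal B|R^{-2\gamma}.\qquad∎$$

## 3. The spectral measure under (D)

In §§3–5 we assume (D), and $E$ always denotes a point of $\Sigma$. Covering $[-N,N]$ by consecutive translates of $J$ shows that
$$Q_N(E)\lesssim_mQ_J(E)\qquad\text{if }J\subset[-N,N]\text{ and }|J|\ge N/m.\tag{7}$$
In particular $(1+c)Q_N\le Q_{2N}\le CQ_N$. So there are $0<\gamma_1\le\gamma_2$ with
$$(N'/N)^{\gamma_1}Q_N(E)\lesssim Q_{N'}(E)\lesssim(N'/N)^{\gamma_2}Q_N(E)\qquad(N'\ge N\ge1),\tag{8}$$
and the same holds for $D_N$.

For $t\ge1$ we have $D_{L(E,t)}(E)\asymp t$. By (8) and Lemma 1, for $t'\ge t\ge1$ and $x\in\Sigma\cap B(E,1/t)$,
$$(t'/t)^{1/\gamma_2}\lesssim\frac{L(E,t')}{L(E,t)}\lesssim(t'/t)^{1/\gamma_1},\qquad L(x,t)\asymp L(E,t).\tag{9}$$

For $0<r\le1$ put $\Lambda(E,r)=Q_{L(E,1/r)}(E)^{-1}$. By (3), $\Lambda(E,r)\asymp r^2\sigma Q_{L(E,1/r)}(E)\sigma$. Applying (8) and (9) to both expressions gives, with $\delta=\gamma_1/\gamma_2$,
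$$s^{2-\delta}\Lambda(E,r)\lesssim\Lambda(E,sr)\lesssim s^\delta\Lambda(E,r)\qquad(0<s\le1).\tag{10}$$
Also $\Lambda(E,1)\asymp1$.

**Lemma 2.** Suppose $g$ is supported in $[-N,N]$, $0<|\operatorname{Im}z|\le1$, and $|z-E|D_N(E)\le A$. Then
$$D_N(E)\,|Q_N(E)^{-1/2}\hat g(z)|\lesssim_A\|G(z)g\| .$$

*Proof.* Let $J$ be $(N,2N]$ or its mirror image. Compare a solution at $z$ with the solution at $E$ that agrees with it at a point of $J$. Lemma 1, used on $J$ and on $[-2N,2N]$, together with (7) gives
$$Q_J(z)\asymp Q_{2N}(z)\asymp Q_N(E).$$
Now apply (4) to $G(z)g$:
$$\|G(z)g\|^2\gtrsim Q_N(E)[\xi_+]+Q_N(E)[\xi_-]\gtrsim Q_N(E)[\sigma\hat g(z)].$$
The claim follows from (3). ∎

**Lemma 3.** For $0<r\le1$,
$$M(B(E,r))\asymp\int\frac{r^2\,dM(x)}{|x-E|^2+r^2}\asymp\Lambda(E,r).$$

*Proof.* Write $L=L(E,1/r)$, $Q=Q_L(E)$ and $\tilde M=Q^{1/2}MQ^{1/2}$. For a unit vector $e$, let
$$g=\mathbf 1_{[-L,L]}T(\cdot\,;E)Q^{-1/2}e,\qquad F=Q^{-1/2}\hat g.$$
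Then $\|g\|=1$ and $F(E)=e$. Lemma 1 and Cauchy–Schwarz give $|F(z)|\lesssim1$ for $|z-E|\le r$. By Cauchy's estimate, $|F-e|\le\frac12$ on $B'=B(E,cr)$, with $c$ independent of $e$.

Take $e$ to be a top eigenvector of $\tilde M(B')$. By (5),
$$1\ge\|F\|_{L^2(B',\tilde M)}\ge\|\tilde M(B')\|^{1/2}-\tfrac12\big(\operatorname{tr}\tilde M(B')\big)^{1/2}\ge(1-2^{-1/2})\|\tilde M(B')\|^{1/2}.$$
Thus $M(B(E,cr))\lesssim\Lambda(E,r)$ for all $r\le1$. By (10), and by $M\le1$ for radii larger than $c$,
$$M(B(E,Ar))\lesssim A^{2-\delta}\Lambda(E,r)\qquad(A\ge1).$$
Summing over dyadic shells proves both upper bounds. It also shows that the region $|x-E|>Ar$ contributes at most $CA^{-\delta}\Lambda(E,r)$ to the integral.

Next apply Lemma 2 with $N=L$, $z=E+ir$ and $g=\delta_0\xi$ for arbitrary $\xi$. By (2), the integral is $\gtrsim\Lambda(E,r)$. Hence $M(B(E,Ar))\gtrsim\Lambda(E,r)$ for a fixed large $A$. Replace $r$ by $r/A$ and use (10). ∎

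## 4. The lower bound in Theorem A

The argument follows the pattern of Bernstein's inverse theorem in approximation theory. On $B(E,1/t)$, the function $e^{-itx}v$ is far from every polynomial of fixed degree. In contrast, the transform of a vector supported in $|n|\ll L(E,t)$ is close to such a polynomial.

Fix $k\ge1$, and put $\varepsilon=1/t$ and $B_E=B(E,\varepsilon)$. Let $\operatorname{osc}_E(f)$ be the distance in $L^2(B_E,M)$ from $f$ to the $\mathbb C^2$-valued polynomials in $x-E$ of degree less than $k$. This is a continuous seminorm on $L^2(M)$.

**Lemma 4.** $\operatorname{osc}_E(e^{-itx}v)\gtrsim_k\mu(B_E)^{1/2}$.

*Proof.* Let $Q=Q_{L(E,t)}(E)$. Let $\tilde M$ be the measure $Q^{1/2}MQ^{1/2}$ in the variable $y=t(x-E)\in[-1,1]$, and put $\tilde M_s=\tilde M([-s,s])$. Lemma 3 and (10) give a fixed $\theta\in(0,1)$ such that
$$s^2\lesssim\tilde M_s\lesssim s^\delta,\qquad \tilde M_{\theta s}\le\tfrac12\tilde M_s\qquad(0<s\le1).$$
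Lemma 3 also gives $|Q^{-1/2}v|^2\asymp\mu(B_E)$. It therefore suffices to bound $\|f\|_{L^2(\tilde M)}$ from below for
$$f(y)=e^{-iy}\xi-\pi(y)=\sum_{m\ge0}f_my^m,\qquad|\xi|=1,\quad\deg\pi<k.$$

Put $A=\max_m|f_m|$. This maximum is attained at some $m\le k$, and $A\ge1/k!$. Let $m\le k$ and $s\le\frac12$. The region $\theta s<|y|\le s$ shows that $f_my^m$ has norm $\gtrsim_k s^{m+1}|f_m|$ on $[-s,s]$. The sum of the higher terms has norm $\lesssim As^{m+1+\delta/2}$ there. Hence
$$\frac{|f_m|}A\lesssim_k s^{-m-1}\Big(\frac{\|f\|_{L^2(\tilde M)}}A+\sum_{i<m}\frac{|f_i|}A\Big)+s^{\delta/2}.$$

Suppose $\|f\|_{L^2(\tilde M)}/A\to0$ along a sequence of such data. Pass to the limit with $s$ fixed, and then let $s\to0$. By induction on $m$, we get $|f_m|/A\to0$ for every $m\le k$. This contradicts the definition of $A$. ∎

For a vector $g$, define
$$m_E(g)^2=\int\frac{\varepsilon^2\,d\mu_g(x)}{|x-E|^2+\varepsilon^2}.$$

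**Lemma 5.** If $g$ is supported in $[-N,N]$ with $N\ge1$, then
$$\operatorname{osc}_E(\hat g)\lesssim_k\min\{1,N/L(E,t)\}^{\gamma_1(k-1)}\,m_E(g).$$

*Proof.* We always have $\operatorname{osc}_E(\hat g)^2\le\mu_g(B_E)\le2m_E(g)^2$. Put $r=1/D_N(E)$. If $r<4\varepsilon$, then $N\gtrsim L(E,t)$ and we are done.

Suppose $r\ge4\varepsilon$, so that $N\le L(E,t)$. Let $F=Q_N(E)^{-1/2}\hat g$. For $|z-E|=r$ and real $x$,
$$|x-z|\ge\frac{|\operatorname{Im}z|}{3r}\,(|x-E|+r).$$
So Lemma 2 and (2) give, on this circle,
$$|F(z)|\lesssim\frac{r^2\,m_E(g)}{\varepsilon\,|\operatorname{Im}z|}.$$
On the same circle, $|(z-E)^2-r^2|=2r|\operatorname{Im}z|$. The maximum principle applied to $((z-E)^2-r^2)F(z)$ yields
$$|F(z)|\lesssim(r/\varepsilon)\,m_E(g)\qquad(|z-E|\le r/2).$$

Hence, on $B_E$, the function $F$ differs from its Taylor polynomial of degree $k-1$ by $O_k\big((\varepsilon/r)^{k-1}m_E(g)\big)$. Lemma 3 gives $\operatorname{tr}(Q_N(E)M(B_E))\lesssim1$, so the same bound holds for $\operatorname{osc}_E(\hat g)$. Finally, $\varepsilon/r\lesssim(N/L(E,t))^{\gamma_1}$ by (8). ∎

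We now prove the lower bound. Choose $k$ with $\gamma_1(k-1)\ge p$. Write $\psi_t=\sum_{j\ge0}g_j$, where $g_0$ is the restriction of $\psi_t$ to $|n|\le1$ and $g_j$ is its restriction to $2^{j-1}<|n|\le2^j$. With $L=L(E,t)$, formula (5) and Lemmas 4 and 5 give
$$L^{p/2}\mu(B_E)^{1/2}\lesssim\sum_j\min\{2^j/L,\ L/2^j\}^{p/2}\;2^{jp/2}m_E(g_j).$$
By Cauchy–Schwarz,
$$L^p\mu(B_E)\lesssim\sum_j2^{jp}m_E(g_j)^2.$$

Let $E$ run over a maximal $\varepsilon$-separated subset of $\Sigma$. The intervals $B_E$ cover $\Sigma$, and separation gives $\sum_Em_E(g)^2\lesssim\|g\|^2$. Using (9), we conclude that
$$\int L(x,t)^p\,d\mu(x)\lesssim\sum_EL(E,t)^p\mu(B_E)\lesssim\sum_j2^{jp}\|g_j\|^2\lesssim X_p(t).$$

## 5. The upper bound in Theorem A

Let $\varepsilon=1/t$ and $z=x+i\varepsilon$. Put
$$h(x)=\varepsilon\int|y-z|^{-2}\,d\mu(y),\qquad k_N(x)=\max_\pm Q_N(x\pm i\varepsilon)^{-1}[v].$$
The next two lemmas do not use (D).

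**Lemma 6.** $\displaystyle P(N,t)\lesssim\int\min\{h(x),\,t\,k_N(x)\}\,dx$.

*Proof.* Let $\Pi(x)\ge0$ be the Poisson kernel of $H$ at $z$. For walks and Schrödinger operators, respectively,
$$\Pi(x)=\frac{e^{-i\bar z}G(\bar z)-e^{-iz}G(z)}{2\pi},\qquad \Pi(x)=\frac{G(z)-G(\bar z)}{2\pi i}.$$
In both cases $\int\Pi(x)\,dx=1$ and $\int e^{-itx}\Pi(x)\,dx=e^{-1}e^{-itH}$.

Let $\phi$ be a unit vector supported in $|n|>N$, and put $h_\phi(x)=\langle\phi,\Pi(x)\phi\rangle$. Positivity of $\Pi$ gives $|\langle\phi,\Pi\psi\rangle|^2\lesssim h_\phi h$.

For $z'\in\{z,\bar z\}$, the vector $w=G(z')\phi$ agrees with $T(\cdot\,;z')w(0)$ on $[-N,N]$. Therefore
$$|\langle w(0),v\rangle|^2\le Q_N(z')[w(0)]\cdot Q_N(z')^{-1}[v]\le\|w\|^2k_N\lesssim t\,h_\phi k_N .$$
Since $\Pi$ is self-adjoint, the two bounds combine to
$$|\langle\phi,\Pi\psi\rangle|^2\lesssim h_\phi\min\{h,tk_N\}.$$
Now $|\langle\phi,\psi_t\rangle|\le e\int|\langle\phi,\Pi(x)\psi\rangle|\,dx$. Apply Cauchy–Schwarz with $\int h_\phi=1$, and take the supremum over $\phi$. ∎

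Let $d=\operatorname{dist}(z,\Sigma)\ge\varepsilon$. The next lemma is an estimate of Combes–Thomas type. It and its consequences hold equally at $\bar z$.

**Lemma 7.** For consecutive intervals $J_-,J,J_+$,
$$d^2Q_J(z)\lesssim\sum_\pm D_{J_\pm}(z)^{-2}Q_{J_\pm}(z).$$

*Proof.* Given $\xi$, put
$$g_\pm=\mathbf 1_{J_\pm}T(\cdot\,;\bar z)Q_{J_\pm}(\bar z)^{-1}\sigma\xi.$$
Then $\hat g_\pm(z)=\sigma\xi$, and (3) gives $\|g_\pm\|^2=D_{J_\pm}(z)^{-2}Q_{J_\pm}(z)[\xi]$.

Let $w_\pm$ solve the inhomogeneous equation with right side $g_\pm$ and vanish to the left of $J_\pm$. By (4), $w_--w_+$ is finitely supported and equals $c(z)T(\cdot\,;z)\xi$ on $J$. It therefore equals $G(z)(g_--g_+)$. Now use $\|G(z)\|\lesssim1/d$. ∎

In particular,
$$D_{J_\pm}(z)\gtrsim1/d\quad\Longrightarrow\quad Q_{J_-\cup J\cup J_+}(z)\ge(1+c)\,Q_J(z).\tag{11}$$
By Lemma 6,
$$X_p(t)\lesssim1+\int\Xi(x)\,dx,\qquad \Xi(x)=\sum_{N=1,2,4,\dots}N^p\min\{h(x),tk_N(x)\}.$$
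We estimate $\Xi$ using $\min\{h,tk_N\}\le h^{3/4}(tk_N)^{1/4}$.

**Case $d>1$.** Apply (11) with one-point intervals $J_\pm$, for which $D=1$. This gives $k_N\le(1+c)^{-N}$. Since $h\le\varepsilon d^{-2}$, we get $\Xi\lesssim\varepsilon^{1/2}d^{-3/2}$. The integral of $\Xi$ over this region is bounded.

**Case $d\le1$.** Choose $E\in\Sigma$ with $|z-E|=d$, and put $\ell=L(E,1/d)$. For $y\in\Sigma$ we have $|y-z|\ge(|y-E|+d)/3$. So Lemma 3 gives
$$h(x)\lesssim\varepsilon d^{-2}\mu(B(E,d)).\tag{12}$$

Fix an integer $m$, and split each of $\pm(N,2N]$ into $m$ intervals of nearly equal length. By (7) and (8), there is $A_m$ such that each piece has $D(E)\ge1/d$ when $N\ge A_m\ell$. Then (6) and (11) give
$$Q_{2N}(z)\ge(1+c)^mQ_N(z),$$
with $c$ independent of $m$. Also $Q_\ell(z)\asymp Q_\ell(E)$ by Lemma 1. Taking $m$ large and using Lemma 3, we obtain
$$k_N(x)\lesssim_p(\ell/N)^{4(p+1)}\mu(B(E,d))\qquad(N\ge\ell).\tag{13}$$

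For $N<\ell$, use (12) and $\varepsilon\le d$. For $N\ge\ell$, use the weighted mean of (12) and (13). In both cases,
$$\min\{h,tk_N\}\lesssim\varepsilon^{1/2}d^{-3/2}\mu(B(E,d))\min\{1,\ell/N\}^{p+1}.$$
For $y\in\Sigma\cap B(E,d)$ we have $|y-z|\le2d$, and $\ell\lesssim L(y,t)$ by (9). Thus
$$\Xi(x)\lesssim\varepsilon^{1/2}d^{-3/2}\ell^p\mu(B(E,d))\lesssim\int\frac{\varepsilon^{1/2}}{|y-x-i\varepsilon|^{3/2}}\,L(y,t)^p\,d\mu(y).$$
The $x$-integral of this kernel is bounded uniformly in $y$ and $\varepsilon$. This proves $X_p(t)\lesssim\int L(y,t)^p\,d\mu(y)$.

Finally, $t\mapsto\int L(E,t)^p\,d\mu$ is nondecreasing. By (9), it is doubling and is at least $ct^{p/\gamma_2}$. So $X_p$ is comparable to its time averages, and $\beta^\pm(p)=\tilde\beta^\pm(p)\ge1/\gamma_2$. This completes the proof of Theorem A. ∎

We record one consequence. Lemma 3 and (10) give $\mu(B(E,1/t))\gtrsim t^{-2}$ for every $E\in\Sigma$. Hence
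$$t^{-2}\max_{E\in\Sigma}L(E,t)^p\lesssim X_p(t)\lesssim\max_{E\in\Sigma}L(E,t)^p.\tag{14}$$
So $\alpha^\pm$ are the upper and lower growth exponents of $\max_{E\in\Sigma}L(E,t)$.

## 6. Proof of Theorem B

Let $s_k=S^k(a)$, $s_{-1}=b$ and $F_k=|s_k|$, so that $s_{k+1}=s_ks_{k-1}$. In §§6–7 we use one-letter transfer matrices, multiplied by constant phases so that their determinant is one. For real $E$ they lie in
$$\mathcal G=\{Y:\ \det Y=1,\ Y^*\sigma Y=\sigma\},$$
which is unitarily conjugate to $SU(1,1)$.

Let $Y_k$ be the transfer matrix over $s_k$, and put $x_k=\frac12\operatorname{tr}Y_k\in\mathbb R$. The standard trace identities are $x_{k+1}=2x_kx_{k-1}-x_{k-2}$ and
$$I=x_{k+1}^2+x_k^2+x_{k-1}^2-2x_{k+1}x_kx_{k-1}-1=-\tfrac14\det(Y_kY_{k+1}-Y_{k+1}Y_k),\tag{15}$$
where $I=I(E)$ does not depend on $k$.

**Step 1: traces are bounded on $\Sigma$.** We follow Sütő [S]. For $E\in\Sigma$ and $k\ge0$, we claim that
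$$|x_k|>1\ \text{ and }\ |x_{k+1}|>1\quad\Longrightarrow\quad|x_kx_{k+1}|\le|x_{k-1}|.\tag{16}$$
Failure of (16) is an open condition in $E$. It passes from $k$ to $k+1$, because it implies $|x_{k+2}|>|x_kx_{k+1}|$. A fixed neighborhood of $E$ would then miss the spectra of the $s_j$-periodic operators for all large $j$. After suitable shifts, a subsequence of these operators converges strongly to an operator of the family. This would give $E\notin\Sigma$.

Let $k\ge1$ and $|x_k|>1$. If a neighboring term also has modulus greater than one, descending induction in (16) gives $|x_k|\le|x_{-1}|$. Otherwise, solving (15) for $x_k$ gives
$$|x_k|\le1+\sqrt{1+I}.\tag{17}$$
Thus $x_k(E)$ is bounded uniformly in $k$ and $E\in\Sigma$.

**Step 2: squares occur at every position and scale.** Fix $\omega$, $n$ and $k\ge2$. We claim that a square $ww$ starts at $n$, where $w$ is a cyclic permutation of $s_j$ for some $j\in[k,k+3]$.

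The words $bb$, $aaa$ and $babab$ do not occur in $\Omega$. It follows that every position of every sequence in $\Omega$ starts one of the squares
$$aa,\quad abab,\quad baba,\quad abaaba,\quad baabaa,\quad baababaaba .$$
Their roots are cyclic permutations of $s_0,\dots,s_3$.

Write $\omega$ as a shift of $S^k(\omega')$ with $\omega'\in\Omega$. The position $n$ lies in some block $S^k(\omega'_i)$. Let $w'w'$ be the listed square that starts at $i$ in $\omega'$. Each of $S^k(aa)$, $S^k(ab)$ and $S^k(ba)$ begins with $s_k$. So, from the start of this block, $\omega$ reads $S^k(w')S^k(w')s_k$. The block is a prefix of both $S^k(w')$ and $s_k$, so the square can be slid to start at $n$. This proves the claim.

The same claim holds for squares ending at $n$. Indeed, $\Omega$ is invariant under reflection, and the reversal of $s_j$ is a cyclic permutation of $s_j$.

**Step 3: doubling.** We use Gordon's two-block argument, as in [S, DKL]. Let $\Phi$ solve the one-letter recursion at $E\in\Sigma$. Step 2 and the Cayley–Hamilton theorem give
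$$\Phi(n)=2x_j\Phi(n+F_j)-\Phi(n+2F_j),\qquad j=j(n)\in[k,k+3].$$

Let $J'$ be adjacent to $J$ on the right, and let both have length $\ell$. Bounded $\ell$ is trivial. Otherwise take the largest $k$ with $2F_{k+3}\le\ell$. Start from $n\in J$ and apply the identity repeatedly to every term whose index is still in $J$.

Each step has length between $F_k\gtrsim\ell$ and $\ell$. So after boundedly many rounds all indices lie in $J'$. The coefficients are bounded by Step 1. The total displacements belong to a set of bounded cardinality that does not depend on $n$. Squaring and summing over $n$ gives $\|\Phi\|_J\lesssim\|\Phi\|_{J'}$.

Squares ending at $n$ give the reverse inequality. Grouping Schrödinger sites in pairs changes only the constants. Thus (D) holds uniformly in $\omega$.

**Step 4: the density of states.** Let $Y(n)$ be the transfer matrix over the first $n$ letters of $s_k$. Put
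$$\Gamma_k=\sum_{0\le n<F_k}Y(n)^*Y(n),\qquad d_k=\sqrt{\det\Gamma_k}.$$
The word $s_k$ occurs within distance $O(F_k)$ of the origin in every $\omega$. So (3), (7) and (8) give
$$D_N(E)\asymp d_k(E)\qquad(N\asymp F_k,\ E\in\Sigma),\tag{18}$$
uniformly in $\omega$. Hence $L(E,t)$ is independent of $\omega$ up to constant factors.

Let $N$ be its value for one fixed $\omega$, and let $B=B(E,1/t)$. By definition, $\nu=\frac12\mathbb E\operatorname{tr}M$, where $\mathbb E$ refers to the unique invariant measure on $\Omega$. Shift invariance and (5) give
$$2(2N+1)\,\nu(B)=\mathbb E\int_B\operatorname{tr}\big(Q_N(x)\,dM(x)\big).$$
By Lemma 1 and (8), $Q_N(x)\asymp\Lambda(E,1/t)^{-1}$ on $B$. By Lemma 3, the right side is therefore comparable to $1$. We conclude that
$$L(E,t)\asymp\nu(B(E,1/t))^{-1}.$$

Theorem A now gives the first formula of Theorem B, and averaging gives the second. For $p=1$, take a maximal $1/t$-separated subset of $\Sigma$. The intervals $B(E,1/t)$ around its points cover $\Sigma$ with bounded overlap. By (9), each contributes an amount comparable to $1$ to the integral. ∎

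**Corollary (intermittency).** For the Fibonacci Hamiltonian at any $\lambda>0$, the phase-averaged first-moment exponent equals $\dim_H\Sigma$. For almost every $\omega$, the functions $p\mapsto\beta^\pm(p)$ are not constant.

*Proof.* By [DGY, Theorems 1.1 and 1.8], the box dimension of $\Sigma$ exists, equals $\dim_H\Sigma$, and is strictly less than $\lim_{p\to\infty}\tilde\beta^\pm(p)$. The first claim then follows from Theorem B. Markov's inequality and the Borel–Cantelli lemma along $t=2^j$, together with the doubling of $X_1$, give $\beta^+(1)\le\dim_H\Sigma$ almost surely. ∎

## 7. Proof of Theorem C

By (18), a bound $d_k(E)\gtrsim y^k$ with $y>1$ implies $L(E,t)\lesssim t^{\log\varphi/\log y}$. The same holds with both inequalities reversed. By Theorem A and (14), it therefore suffices to estimate $d_k$.

Assume for now that $I_->0$, and let $E\in\Sigma$ and $k\ge2$. As in (3), $\sigma\Gamma_k\sigma=d_k^2\Gamma_k^{-1}$. Hence $R_k=(\Gamma_k/d_k)^{1/2}$ belongs to $\mathcal G$. In an orthonormal basis diagonalizing $\sigma$, write
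$$\tilde Y_j=R_kY_jR_k^{-1}=\begin{pmatrix}\zeta_j&\chi_j\\\bar\chi_j&\bar\zeta_j\end{pmatrix},\qquad|\zeta_j|^2-|\chi_j|^2=1,\quad\operatorname{Re}\zeta_j=x_j .$$
Since $\det(1+\tilde Y_j^*\tilde Y_j)=4|\zeta_j|^2$, we have
$$\sqrt{\det(\Gamma_k+Y_j^*\Gamma_kY_j)}=2|\zeta_j|\,d_k.\tag{19}$$

**The bound $\alpha^+<1$.** In $s_{k+3}=s_ks_{k-1}s_ks_ks_{k-1}$, the transfer matrices between the starting points of successive copies of $s_k$ are $Y_{k+1}$ and $Y_k$. The function $\sqrt{\det}$ is superadditive on positive $2\times2$ matrices. So (19) gives
$$d_{k+3}\ge\big(1+2\max\{|\zeta_k|,|\zeta_{k+1}|\}\big)d_k+2d_{k-1}.\tag{20}$$

If both $|\zeta_k|$ and $|\zeta_{k+1}|$ were close to $1$, then $\tilde Y_k$ and $\tilde Y_{k+1}$ would be close to diagonal unitaries. Their commutator would be small, contradicting (15) and $I\ge I_-$. Hence
$$d_{k+3}\ge(3+c)d_k+2d_{k-1},\qquad c=c(I_-)>0.$$
Since $\varphi^4=3\varphi+2$, it follows that $d_k\gtrsim y^k$ for some $y>\varphi$, uniformly on $\Sigma$. Thus $\alpha^+<1$.

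**The explicit upper bound.** The word $s_k$ occurs in $s_{k+2}$ at positions $0$, $F_k$ and $F_{k+1}$. The relative transfer matrices of the three pairs of occurrences are $Y_k$, $Y_{k-1}$ and $Y_{k+1}$. The Gram matrices of any two occurrences add up to at most $2\Gamma_{k+2}$. By (19),
$$d_{k+2}\ge m\,d_k,\qquad m=\max\{|x_{k-1}|,|x_k|,|x_{k+1}|\}.$$
By (16), $|x_{k-1}x_kx_{k+1}|\le m^2$, so $I\le5m^2$. Hence $d_k\gtrsim(I_-/5)^{k/4}$, which gives the stated bound on $\alpha^+$.

**The explicit lower bound.** We first show that
$$|x_k(E)|\le1\quad\Longrightarrow\quad d_k(E)\lesssim|x_k'(E)|.\tag{21}$$
For a one-letter matrix $Y$ we have $Y^{-1}Y'=i\sigma W$. Here $W=\frac12(1+Y^*Y)$ for walks and $W=\operatorname{diag}(1,0)$ for the Hamiltonian. The product rule gives
$$Y_k^{-1}Y_k'=i\sigma\Delta_k,\qquad \Delta_k=\sum_{0\le n<F_k}Y(n)^*W_nY(n)\asymp\Gamma_k.$$
Also $\operatorname{tr}(\sigma\Delta_k)=0$, because $\det Y_k\equiv1$. Conjugating by $R_k$, we find
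$$2x_k'=\operatorname{tr}\big(Z\,R_k^{-1}\Delta_kR_k^{-1}\big),\qquad Z=(\tilde Y_k-x_k)\,i\sigma .$$
The matrix $Z$ is Hermitian with determinant $1-x_k^2\ge0$, so it is semidefinite. Since $R_k^{-1}\Delta_kR_k^{-1}\asymp d_k$, we get $|x_k'|\gtrsim d_k\|Z\|$.

By (18) and (8), $d_{k+3}\lesssim d_k$. So (20) gives $\|\tilde Y_{k+1}\|\lesssim1$. Then (15) gives $\sqrt{I_-}\le\|Z\|\,\|\tilde Y_{k+1}\|\lesssim\|Z\|$. This proves (21).

Next we show that, for large $k$ and uniformly on $\Sigma$, the terms $x_k$ and $x_{k+1}$ cannot both have modulus greater than one. If they did, iterating (16) would give, for $0\le j\le k$,
$$\log|x_{-1}|\ge F_j\log|x_j|+F_{j-1}\log|x_{j+1}|,$$
with all logarithms positive. Then $|x_{k-2}|,\dots,|x_{k+1}|$ would all be $1+o(1)$ as $k\to\infty$. The identity $2x_{k+1}x_kx_{k-1}=x_{k+1}^2+x_{k+1}x_{k-2}$ would force $x_{k+1}x_kx_{k-1}=1+o(1)$. So $I=o(1)$, contradicting $I\ge I_-$.

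Put $\Theta=2+\sqrt{I_+}$ and $y_k=|x_k'|$. By (17), $|x_k|\le\Theta$ for large $k$. Differentiating the trace recursion gives
$$y_{k+1}\le2|x_{k-1}|\,y_k+2|x_k|\,y_{k-1}+y_{k-2}.\tag{22}$$
Let $w_k=\Theta^{-1/3}$ if $|x_{k-1}|>1$, and $w_k=1$ otherwise. We claim that $y_k\le C(3\Theta^{2/3})^kw_k$. Choose $C$ to cover the initial indices. By (22), the induction step follows from
$$\frac{2|x_{k-1}|w_k}{3\Theta^{2/3}}+\frac{2|x_k|}{9\Theta^{4/3}}+\frac1{27\Theta^2}\le w_{k+1}.$$
If $|x_k|\le1$, the left side is at most $\frac23+\frac29+\frac1{27}<1$. If $|x_k|>1$, then $|x_{k-1}|\le1$, and the left side is at most $\frac{25}{27}\Theta^{-1/3}$. This proves the claim.

For large $k$, (21) applies at $k$ or at $k+1$, and $d_k\le d_{k+1}$. Hence $d_k\lesssim(3\Theta^{2/3})^k$ uniformly on $\Sigma$. This completes part 1.

**Part 2.** Put $h_a=\operatorname{artanh}\sin\theta_a$ and $h_b=\operatorname{artanh}\sin\theta_b$. The invariant vanishes only at $E=0$ and $E=\pi$. At these energies the one-letter matrices are $e^{-h\sigma_1}$ and $-e^{h\sigma_1}$, respectively, where $h\in\{h_a,h_b\}$ and $\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix}$. So
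$$|x_k|=\cosh(F_{k-1}h_a+F_{k-2}h_b).$$
If $\varphi h_a+h_b\ne0$, this is unbounded. By Step 1 of §6, $0,\pi\notin\Sigma$, and hence $I_->0$.

Suppose instead that $\varphi h_a+h_b=0$. A Fibonacci factor of length $n$ contains $n/\varphi+O(1)$ letters $a$. So the sums of $h_{\omega_j}$ over intervals are bounded, and the matrices $T(n,m;0)$ are bounded. Thus $0\in\Sigma$ and $L(0,t)\asymp t$. By (14), $\alpha^\pm=1$.

**Part 3.** We use three facts from [DFO, Propositions 7.5 and 7.7, Lemma 7.11], valid for $\theta_b\in(0,\frac\pi2)$ and $\theta_a$ close to $\frac\pi2$:

- $\Sigma$ is the set of energies with bounded trace orbit.
- $|\sin E|\ge\sin\theta_b$ on $\Sigma$.
- For $k\ge0$, every band of $\{|x_k|\le1\}$ contains a band of $\{|x_{k+2}|\le1\}$.

The second fact gives $I_\pm\asymp\kappa^2$. So part 1 yields everything except the lower bound on $\alpha^-$.

By the third fact and compactness, there is an energy $E$ with $|x_k(E)|\le1$ for all even $k\ge0$. Its odd terms are bounded by (17), so $E\in\Sigma$. At this energy, applying (22) twice from an even index shows that $\max\{y_k,y_{k-1},y_{k-2}\}$ grows by a factor of at most $6\Theta+7$ in two steps. By (21), $d_k(E)\lesssim(6\Theta+7)^{k/2}$. Since $\Theta\le2+\kappa$, (14) gives
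$$\alpha^-\ge\frac{2\log\varphi}{\log(6\kappa+19)}.\qquad∎$$
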